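\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\renewcommand\theenumi{\alph{enumi}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\on}{\operatorname}
\newcommand{\codim}{\on{codim}}
\newcommand{\Mat}{\on{Mat}}
\newcommand{\fix}{\on{fix}}
\newcommand{\im}{\on{im}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\ovl}{\overline}
\newcommand{\ti}{\tilde}

\begin{document}

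\title[Fibers of word maps]{Fibers of word maps and the probabilistic
  Waring problem for finite simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Larsen, Shalev and Tiep proved that a product of $O(\ell^4)$
non-trivial words of length at most $\ell$ in disjoint variables is
almost uniformly distributed, in the $L^\infty$ sense, on all large
finite simple groups.  We show that $O(\ell)$ words suffice, which is
optimal.  We also obtain the optimal order $1/\ell$ for the exponents
bounding the fibers and the Fourier coefficients of a single word.
The main step is geometric.  In any characteristic, the fibers of a
non-trivial word map on a semisimple group $G$ have codimension at
least an absolute constant times $\on{rank}(G) + \dim(G)/\ell$.  If
$G$ is simply connected and its Weyl group contains $-1$, we show that
the composition of any non-trivial word map with the Steinberg map is
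flat.
\end{abstract}

\maketitle

\tableofcontents

Let $w$ be a non-trivial word of length $\ell$ and $p_{w,\Gamma}$ the
distribution of its values on a finite simple group $\Gamma$.  We
prove that there is an absolute constant $c > 0$ such that, once
$\Gamma$ is large in terms of $\ell$,
$$ p_{w,\Gamma}(g) \leq |\Gamma|^{-c/\ell}, \qquad \Big| \sum_{h \in
  \Gamma} p_{w,\Gamma}(h) \chi(h) \Big| \leq \chi(1)^{1 - c/\ell} $$
for all $g \in \Gamma$ and all irreducible characters $\chi$ (Theorem
\ref{finite}).  As a consequence, a product of words of lengths
$\ell_1,\ldots,\ell_t$ in disjoint variables is almost uniform in
$L^\infty$ as soon as $\sum 1/\ell_i$ exceeds an absolute constant
(Theorem \ref{waring}).  The difficult groups are those of Lie type
whose rank is large but smaller than $\ell$.  For these we bound the
dimensions of the fibers of $w$ on algebraic groups (Theorems
\ref{steinberg} and \ref{fibers}), by passing through any given point
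a family on which the behavior of $w$ at infinity can be computed.

\section{Word maps and word measures}

In this section we fix notation, describe the examples that limit what
can be proved, and state the results on finite simple groups that we
use.  The subject begins with the theorem of Borel \cite{borel} that
non-trivial word maps on semisimple groups are dominant.
Larsen-Shalev \cite{ls:fibers} showed that $p_{w,\Gamma}(g) \leq
|\Gamma|^{-\epsilon}$ for large finite simple $\Gamma$, with an
exponent $\epsilon$ of order $\ell^{-2}$.  Larsen-Shalev-Tiep
\cite[Theorems 4 and 5]{lst} showed that products of $O(\ell^4)$
disjoint words are almost uniform in $L^\infty$ and define flat
morphisms.  Glazer-Hendel \cite[Section 1]{gh} asked for the optimal
power of $\ell$ in the latter statement.  For the compact groups
$SU(n)$, Avni-Glazer-Larsen \cite{agl} obtained a small ball estimate
with exponent of order $\ell^{-1}$ for $n > 8 \ell$, and of order
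$\ell^{-3}$ otherwise.  See Breuillard-Glazer \cite{bg} for a survey.

A {\em word} is an element $w$ of a free group on letters
$x_1,\ldots,x_d$, written in reduced form.  It defines a map $w: G^d
\to G$ for any group $G$.  Unused letters play no role, so when
convenient we assume that $d$ is at most the length of $w$.  Finite
simple groups are non-abelian.  Varieties are over an algebraically
closed field $k$ of arbitrary characteristic, semisimple groups are
connected, and the codimension of a closed subset is the least
codimension of a component.

\subsection{Word measures}

\begin{definition} Let $\Gamma$ be a finite group and $w$ a word.
\begin{enumerate}
\item (Word measure) Set $p_{w,\Gamma}(g) = |w^{-1}(g)|/|\Gamma|^d$.
\item (Fourier coefficients) For an irreducible character $\chi$ set
  $$ a_w(\chi) = \chi(1)^{-1} \sum_{g \in \Gamma} p_{w,\Gamma}(g)
  \chi(g) .$$
\item (Convolution) The word $w_1 * \cdots * w_t$ is the product of
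  copies of $w_1,\ldots,w_t$ written in disjoint sets of letters.
\item (Almost uniformity) The word $w$ is {\em almost uniform in
  $L^\infty$} if
  $$ \max_{g \in \Gamma} \big| |\Gamma| \, p_{w,\Gamma}(g) - 1 \big|
  \to 0 $$
  as $|\Gamma| \to \infty$ through finite simple groups.
\end{enumerate}
\end{definition}

Since $p_{w,\Gamma}$ is a class function, Schur's lemma gives $a_{w_1
  * w_2} = a_{w_1} a_{w_2}$, and Fourier inversion gives
\begin{equation} \label{inversion}
\big| |\Gamma| \, p_{w,\Gamma}(g) - 1 \big| \leq \sum_{\chi \neq 1}
\chi(1)^2 |a_w(\chi)| .
\end{equation}
The word $\ti{w} = w * w^{-1}$ has twice the length of $w$ and
satisfies
\begin{equation} \label{square}
p_{w,\Gamma}(g)^2 \leq p_{\ti{w},\Gamma}(1) .
\end{equation}

\begin{example} \label{powers} (Power words)
\begin{enumerate}
\item (Alternating groups) Counting the products of $2 \lfloor n/2\ell
  \rfloor$ disjoint $\ell$-cycles gives $p_{x^\ell,A_n}(1) \ge
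  |A_n|^{-1/\ell + o(1)}$ as $n \to \infty$.  Hence $x^{\ell_1} *
  \cdots * x^{\ell_t}$ is not almost uniform in $L^\infty$ if $\sum
  1/\ell_i < 1$.
\item (Algebraic groups) Let $G$ be adjoint simple of rank $r$, let
  $\rho^\vee$ be half the sum of the positive coroots, and suppose
  that $k$ contains a primitive $\ell$-th root of unity $\zeta$.  The
  roots of the centralizer of $\rho^\vee(\zeta)$ are those of height
  divisible by $\ell$.  The number of positive roots of a given height
  is a non-increasing function of the height.  So the fiber $\{ x^\ell
  = 1 \}$ has codimension at most $r + \dim(G)/\ell$, and at most $r$
  if $\ell$ is at least the Coxeter number.
\end{enumerate}
\end{example}

\subsection{Dimensions of fibers}

\begin{lemma} \label{dims}
\begin{enumerate}
\item \label{pull} {\rm (Pull-back)} Let $\Phi: Y \to Y'$ be a
  morphism of smooth irreducible varieties and $Z \subset Y'$ closed
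  and irreducible.  If $\Phi^{-1}(Z)$ is non-empty then $\codim
  \Phi^{-1}(Z) \leq \codim Z$.
\item \label{lead} {\rm (Leading terms)} Let $F_1,\ldots,F_j$ be
  polynomials on $\bA^N$ of degree at most $D \ge 1$, and
  $H_1,\ldots,H_j$ their homogeneous parts of degree $D$.  Then
  $\dim \{ F = 0 \} \leq \dim \{ H = 0 \}$.
\item \label{isog} {\rm (Isogenies)} Let $\ti{G} \to G$ be a
  surjective homomorphism of algebraic groups with finite kernel.  The
  dimension of the fiber of $w$ over $g \in G$ is the largest
  dimension of a fiber of $w$ over a lift of $g$ to $\ti{G}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For \eqref{pull}, intersect the graph of $\Phi$ with $Y \times Z$ in
the smooth variety $Y \times Y'$.  For \eqref{lead}, the closure in
$\bP^N$ of a component of dimension $e \ge 1$ meets the hyperplane at
infinity in dimension $e-1$, and the $H_i$ vanish on this
intersection.  For \eqref{isog}, the map $\ti{G}^d \to G^d$ is finite
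and surjective.
\end{proof}

\subsection{Finite simple groups}

For a finite simple group $\Gamma$, denote by $k(\Gamma)$ the number
of conjugacy classes and by $m(\Gamma)$ the least degree of a
non-trivial irreducible character.  The following results are used
without proof.

\begin{theorem} \label{known}
\begin{enumerate}
\item \label{lp} {\rm (Points on subvarieties, Larsen-Pink
  \cite[Sections 3 and 4]{lp})} Fix an irreducible root system and
  integers $d,M$.  There is a constant $C$ with the following
  property.  Let $G$ be an adjoint simple group of this type in
  positive characteristic, $\sigma$ a Steinberg endomorphism, and $Z
  \subset G^d$ a closed subset defined by equations of degree at most
  $M$ in the matrix entries of the adjoint representation.  Then
  $$ | Z \cap (G^\sigma)^d | \leq C |G^\sigma|^{\dim Z/\dim G} .$$
\item \label{lt} {\rm (Characters in Lie type, Larsen-Tiep
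  \cite[Theorem A]{lt})} There is an absolute constant $\gamma > 0$
  such that for every finite simple group $\Gamma$ of Lie type,
  irreducible character $\chi$, and element $g$ with conjugacy class
  $g^\Gamma$,
  $$ |\chi(g)| \leq \chi(1)^{1 - \gamma \log |g^\Gamma|/\log |\Gamma|}.$$
\item \label{classes} {\rm (Class numbers, Liebeck-Pyber \cite{lpy}
  together with Landazuri-Seitz \cite{lz})} There is an absolute
  constant $A > 0$ such that $k(\Gamma) \leq m(\Gamma)^A$ for every
  finite simple group of Lie type.
\item \label{ls} {\rm (Characters of symmetric groups, Larsen-Shalev
  \cite[Theorem 1.3]{ls:chars})} For all sufficiently large $n$, if $g
  \in S_n$ has at most $n^{0.9}$ fixed points then $|\chi(g)| \leq
  \chi(1)^{0.96}$ for every irreducible character $\chi$ of $S_n$.
\item \label{zeta} {\rm (Character degrees, Liebeck-Shalev
  \cite[Theorem 1.1]{lish})} As $|\Gamma| \to \infty$ through finite
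  simple groups, $\sum_{\chi \neq 1} \chi(1)^{-2} \to 0$.  In
  particular $m(\Gamma) \to \infty$.
\end{enumerate}
\end{theorem}

\section{Fibers on semisimple groups}

In this section we prove two lower bounds for the codimension of a
fiber of a word map.  The first does not depend on the word, and the
second is inversely proportional to its length.  Both proofs deform an
arbitrary point of $G^d$ to infinity in such a way that consecutive
letters cannot cancel, as in the ping-pong argument of Tits
\cite{tits}.

\subsection{Divisors in products of flag varieties}

Let $G$ be simply connected and semisimple of rank $r$.  For $a =
1,\ldots,r$ let $V_a$ be the irreducible representation with
fundamental highest weight $\omega_a$, and $\chi_a$ its character.
Define an involution $a \mapsto a^*$ by $V_{a^*} = V_a^\vee$, and let
$r^*$ be the number of its orbits.  Thus $r^* \ge r/2$, and $r^* = r$
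iff the Weyl group contains $-1$.  For simple $G$ this holds except in
types $A_r$ with $r \ge 2$, $D_r$ with $r$ odd, and $E_6$.  Call a
subset $I \subset \{ 1,\ldots,r \}$ {\em admissible} if it contains at
most one element of each orbit.

Let $\BB$ be the variety of Borel subgroups.  For $b \in \BB$ denote
by $v_a(b) \in V_a$ resp. $f_a(b) \in V_a^\vee$ a generator of the
line fixed by $b$.  For each simple root, with index $e$, let $\BB \to
\BB_e$ be the $\bP^1$-bundle given by the corresponding minimal
parabolic.  The line spanned by $v_a(b)$ resp. $f_a(b)$ is constant
along its fibers if $e \neq a$ resp. $e \neq a^*$.

\begin{lemma} \label{proper}
Let $I$ be admissible.  For each $a \in I$ choose $g_a \in G$ and two
distinct indices $\mu(a), \nu(a) \in \{ 1,\ldots,M \}$, and set
$$ D_a = \{ (b_1,\ldots,b_M) \in \BB^M \mid \lan f_a(b_{\mu(a)}), g_a
v_a(b_{\nu(a)}) \ran = 0 \} .$$
Every component of $\bigcap_{a \in I} D_a$ has codimension $|I|$.
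\end{lemma}

\begin{proof}
Each $D_a$ is the zero locus of a section of a line bundle, so the
codimension is at most $|I|$.  Moreover $D_a \neq \BB^M$, because
$\mu(a) \neq \nu(a)$ and the vectors $v_a(b)$ span $V_a$.  We argue by
induction on $|I|$, the case $I = \emptyset$ being trivial.  Suppose
that $Z$ is a component of codimension less than $|I|$.  By the
inductive hypothesis, $Z$ is a component of
$$Z_a = \bigcap_{a' \in I - \{ a \}} D_{a'}$$
for every $a \in I$.

Consider the $\bP^1$-bundle on $\BB^M$ given by $\BB \to \BB_e$ in one
of the factors.  The divisor $D_{a'}$ is a union of fibers unless $e
\in \{ a', (a')^* \}$.  Since $I$ is admissible, this exception occurs
for at most one $a' \in I$.  So some $Z_a$ is a union of fibers, and
hence so is its component $Z$.  This holds for every $e$ and every
factor.  The minimal parabolics containing a Borel subgroup generate
$G$, so $Z = \BB^M$.  This contradicts $D_a \neq \BB^M$.
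\end{proof}

\subsection{Fundamental characters of words}

For a word $w$ and a subset $I \subset \{ 1,\ldots,r \}$ let
$$ \pi_{w,I} = (\chi_a \circ w)_{a \in I} : G^d \to \bA^{I} .$$

\begin{proposition} \label{slice}
Let $w$ be a non-trivial word and $I$ an admissible set of size $s \ge
1$.  For every $x \in G^d$ there is a morphism $\Phi: \bG_m^s \to G^d$
such that $\Phi(1,\ldots,1) = x$ and $\pi_{w,I} \circ \Phi$ is finite.
\end{proposition}

\begin{proof}
Conjugating $w$ does not change $\pi_{w,I}$, so we may assume that $w$
is cyclically reduced, of length $\ell$.  Fix opposite Borel subgroups
$B^+,B^-$.  Let $\lambda = 2 \rho^\vee$ be the sum of the positive
coroots and $N_a = \lan \omega_a, \lambda \ran > 0$.  The action of
$\lambda(\tau)$ on $V_a$ is a Laurent polynomial in $\tau$ with
exponents between $-N_a$ and $N_a$.  Its extreme coefficients are the
projections onto the lowest and highest weight lines.  Thus for $h \in
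G$ and $b^\pm = h B^\pm h^{-1}$, the coefficient of $\tau^{\pm N_a}$
in $h \lambda(\tau) h^{-1}$ is a non-zero multiple of
\begin{equation} \label{rankone}
v_a(b^\pm) \otimes f_a(b^\mp) .
\end{equation}

For $h = (h_{ij}) \in G^{ds}$ define $\Phi = (\Phi_1,\ldots,\Phi_d)$
and functions $F_a$ by
$$ \Phi_i(\tau) = x_i \prod_{j=1}^s h_{ij} \lambda(\tau_j)
h_{ij}^{-1}, \qquad F_a(\tau) = \chi_a(w(\Phi(\tau))) .$$
Let $\partial = (\bP^1)^s - \bG_m^s$ be the boundary divisor.  Each
variable $\tau_j$ occurs in exactly $\ell$ factors of $w(\Phi(\tau))$,
so $F_a$ extends to a section $\ovl{F}_a$ of $\mathcal{O}(\ell N_a
\partial)$.  We claim that for general $h$ the sections $\ovl{F}_a, a
\in I$, have no common zero on $\partial$.

Fix $\tau \in \partial$ and let $S \neq \emptyset$ be the set of $j$
with $\tau_j \in \{ 0, \infty \}$.  Fix also the $h_{ij}$ with $j
\notin S$.  We regard the Borel subgroups
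$$b_{ij}^\pm = h_{ij} B^\pm h_{ij}^{-1}, \quad 1 \leq i \leq d, \ j
\in S,$$
as $M = 2d|S|$ variables.  The map sending $(h_{ij})_{j \in S}$ to
these variables is a principal torus bundle over an open subset of
$\BB^M$.  Up to a non-zero scalar, $\ovl{F}_a(\tau)$ is the trace of
the operator obtained from $w(\Phi(\tau))$ by replacing each factor
$(h_{ij} \lambda(\tau_j) h_{ij}^{-1})^{\pm 1}$ with $j \in S$ by the
appropriate operator \eqref{rankone}.  This trace is a product, over
the pairs of cyclically consecutive replaced factors, of terms
\begin{equation} \label{junction}
\lan f_a(b), g \, v_a(b') \ran .
\end{equation}
Here $b, b'$ are among our variables, and $g \in G$ is the product of
the intervening factors, which are fixed.

The symbols $b$ and $b'$ denote the same variable only if the two
replaced factors have the same indices $(i,j)$ and opposite exponents.
Every letter of $w$ contributes at least one replaced factor, so this
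would require cyclically adjacent letters $x_i, x_i^{-1}$ in $w$,
which we have excluded.  If all $\ovl{F}_a(\tau)$ vanish, then for
each $a \in I$ one of the terms \eqref{junction} vanishes.  By Lemma
\ref{proper}, this defines a subset of codimension at least $s$.  So
for each $\tau \in \partial$ the set of $h \in G^{ds}$ for which
$\tau$ is a common zero has codimension at least $s$.  Since $\dim
\partial = s-1$, the claim follows.

Choose $h$ as in the claim.  Let $R$ be a valuation ring over $k$ with
fraction field $K$, and $\tau \in (K^\times)^s$ a point with
$F_a(\tau) \in R$ for all $a \in I$.  If $\tau$ specialized to a point
of $\partial$, then some $\ovl{F}_a$ would be non-zero at that point,
and $F_a(\tau)$ would have negative valuation.  Hence $\tau \in
(R^\times)^s$.  The morphism $(F_a)_{a \in I}$ is therefore proper.
Being affine, it is finite.
\end{proof}

\begin{theorem} \label{steinberg}
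Let $G$ be simply connected and semisimple, $w$ a non-trivial word,
and $I$ admissible.  Then $\pi_{w,I}$ is flat and surjective.  In
particular, if the Weyl group contains $-1$ then the composition of
$w$ with the Steinberg map $(\chi_1,\ldots,\chi_r): G \to \bA^r$ is
faithfully flat.
\end{theorem}

\begin{proof}
Let $Z$ be a component of a fiber, choose $x \in Z$, and let $\Phi$ be
as in Proposition \ref{slice}.  The set $\Phi^{-1}(Z)$ is finite and
non-empty, so $\codim Z \ge |I|$ by Lemma \ref{dims} \eqref{pull}.  A
morphism of smooth irreducible varieties whose fibers have the
expected dimension is flat.  It is surjective because the finite
morphism $\pi_{w,I} \circ \Phi$ is.
\end{proof}

The integer $r^*$ depends only on the root system, and so is defined
for any semisimple group.

\begin{corollary} \label{rank}
Let $G$ be semisimple, $w$ a non-trivial word, and $g \in G$ an
element with conjugacy class $g^G$.  Then
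$$ \codim w^{-1}(g) \ge r^* + \dim g^G .$$
\end{corollary}

\begin{proof}
By Lemma \ref{dims} \eqref{isog} we may assume that $G$ is simply
connected.  Take $I$ admissible of size $r^*$.  The set $w^{-1}(g^G)$
lies in a fiber of $\pi_{w,I}$, and if non-empty has dimension $\dim
w^{-1}(g) + \dim g^G$.
\end{proof}

\begin{remark}
\begin{enumerate}
\item (Sharpness) If the Weyl group contains $-1$, then Corollary
  \ref{rank} is sharp by Example \ref{powers}.  In this case it also
  shows that every non-trivial word map is flat over the set of
  regular elements.
\item (Earlier work) For these types, the surjectivity in Theorem
  \ref{steinberg} goes back to Bandman-Zarhin \cite{bz} for $SL_2$ and
  Gordeev-Kunyavski\u{\i}-Plotkin \cite{gkp} in general.
\item (Remaining types) We do not know whether $r^*$ can be replaced
  by $r$ for the other types.  If a pair of adjacent letters and its
  inverse both occur in $w$, then $\ovl{F}_a$ and $\ovl{F}_{a^*}$
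  share a factor \eqref{junction} on the boundary, so our argument
  does not apply.
\end{enumerate}
\end{remark}

\subsection{Unipotent blocks}

To take the length into account we use deformations by large abelian
unipotent subgroups.  Glazer-Hendel \cite[Section 7]{gh} restricted
word maps on $SL_{2n}$ to products of two opposite such subgroups, and
applied general estimates for matrix polynomials.  Here the subgroups
are chosen, depending on the point, so that the leading term is a
power of a single matrix.

Let $E = k^n$.  In the {\em linear case}, $G = SL(E)$.  In the {\em
  form case}, $E$ carries a quadratic form $Q$ with non-degenerate
polarization $\lan \ , \ \ran$, resp. a non-degenerate alternating
form $\lan \ , \ \ran$, and $G$ is the identity component of the
isometry group.  We set $\varepsilon = 1$ resp. $\varepsilon = -1$,
and $Q = 0$ in the alternating case.  A subspace is {\em totally
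  singular} if $Q$ and $\lan \ , \ \ran$ vanish on it.  For a map $V:
k^m \to E$ with columns $v_1,\ldots,v_m$, write $V^*: E \to k^m$ for
the map $e \mapsto (\lan v_i,e \ran)_i$.  We assume that $m \ge 1$ and
$n \ge 12 m$.

\begin{definition}
\begin{enumerate}
\item (Blocks) A {\em block} is a pair $\beta = (V,W)$ consisting of
  an injection $V: k^m \to E$ and a surjection $W: E \to k^m$ with $WV
  = 0$.  In the form case we write $W = U^*$ and require that $\im V +
  \im U$ is totally singular of dimension $2m$.  The group $G$ acts on
  blocks by $h \beta = (hV, W h^{-1})$.
\item (Unipotent elements) For $X \in \Mat_m$ set $u_\beta(X) = 1 +
  N_\beta(X)$, where
  $$ N_\beta(X) = V X W \quad \text{resp.} \quad N_\beta(X) = V X U^* -
  \varepsilon U X^T V^* $$
  in the linear resp. form case.
\item (Linked blocks) Blocks $(V_1,W_1)$ and $(V_2,W_2)$ are {\em
  linked} if $W_1 V_2$ and $W_2 V_1$ are non-zero scalar matrices and,
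  in the form case, $V_1^* V_2 = 0$.
\end{enumerate}
\end{definition}

We have $N_\beta(X)^2 = 0$.  In the form case $N = N_\beta(X)$ has
totally singular image and satisfies $\lan Ne,e' \ran + \lan e,Ne'
\ran = 0$, and in the quadratic case also $\lan Ne,e \ran = 0$.
Therefore
$$ u_\beta(X) \in G, \qquad u_\beta(X)^{-1} = u_\beta(-X) .$$
Being linked is a symmetric and $G$-invariant relation.  If $\beta_1 =
(V_1,W_1)$ and $\beta_2 = (V_2,W_2)$ are linked, then
\begin{equation} \label{step}
N_{\beta_1}(X) V_2 = \kappa V_1 X
\end{equation}
for a constant $\kappa \in k^\times$.

\begin{lemma} \label{linked}
\begin{enumerate}
\item \label{clique} There are infinitely many pairwise linked blocks.
\item \label{chain} For any blocks $\beta,\beta'$ there are blocks
  $\beta = \beta_0, \beta_1, \ldots, \beta_4 = \beta'$ in which each
  is linked to the next.
\end{enumerate}
\end{lemma}

\begin{proof}
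For \eqref{clique}, choose $V^1,V^2: k^m \to E$ and $W^1,W^2: E \to
k^m$ with $W^i V^j = \delta_{ij} 1$.  In the form case use $2m$
orthogonal hyperbolic planes to do this with $W^i = (U^i)^*$ and with
both $\im V^1 + \im V^2$ and $\im U^1 + \im U^2$ totally singular.
For $z \in k$ set $V_z = V^1 + z V^2$ and $W_z = W^2 - z W^1$.  Then
$W_z V_{z'} = (z' - z) 1$, so the $(V_z,W_z)$ are pairwise linked
blocks.

For \eqref{chain}, call two blocks {\em independent} if the columns of
$V_1,U_1,V_2,U_2$ are linearly independent in the form case, resp. if
the columns of $V_1,V_2$ are independent and so are the rows of
$W_1,W_2$ in the linear case.  It suffices to show that any two blocks
are both independent of some third block, and that any two independent
blocks are both linked to some third block.

In the linear case the first statement is clear.  For the second,
choose $V$ with $W_1 V = W_2 V = 1$.  After adding a general map into
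$\ker W_1 \cap \ker W_2$, we may assume that the columns of
$V_1,V_2,V$ are independent.  Then choose $W$ with $W V_1 = W V_2 = 1$
and $WV = 0$.

In the form case we use the following fact.  Let $e_1,\ldots,e_j$ be
independent vectors with $j \leq 4m$.  Then there are vectors
$y_1,\ldots,y_{2m}$, independent modulo the $e_i$ and spanning a
totally singular subspace, for which the pairings $\lan e_i, y_l \ran$
take any prescribed values.  Indeed, the $e_i$ lie in a non-degenerate
subspace $E_0$ of dimension at most $8m$.  Choose $y_l^0 \in E_0$ with
the prescribed pairings.  The space $E_0^\perp$ contains $2m$
orthogonal hyperbolic pairs $z_l,z_l'$ with $\lan z_l,z_l' \ran = 1$,
and we may take
$$ y_l = y_l^0 + z_l - Q(y_l^0) z_l' - \sum_{i < l} \lan y_i^0,y_l^0
\ran z_i' .$$
Apply this fact to a basis of the span of the columns of
$V_1,U_1,V_2,U_2$, and let the $y_l$ be the columns of $V$ and $U$.
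This proves the first statement.  If the two blocks are independent,
we may prescribe $U_i^* V = U^* V_i = 1$ and $V_i^* V = 0$ for $i =
1,2$, which proves the second.
\end{proof}

\subsection{Leading terms}

\begin{proposition} \label{power}
Let $G$ and $m$ be as in the previous subsection and $w$ a non-trivial
word of length $\ell$.  For every $x \in G^d$ there are a block
$(V,W)$, a morphism $\Phi: \Mat_m \to G^d$ with $\Phi(0) = x$, and a
constant $\kappa \in k^\times$ such that
$$ W \, w(\Phi(X)) \, V = \kappa X^{5 \ell} + (\text{terms of degree
  less than } 5 \ell) .$$
\end{proposition}

\begin{proof}
By Lemma \ref{linked}, choose $2d+1$ pairwise linked blocks
$$ \beta = (V,W), \quad \beta_i = (V_i,W_i), \quad \beta_i' =
(V_i',W_i'), \qquad i = 1,\ldots,d,$$
and for each $i$ a chain of linked blocks $\beta_i = \beta_{i0},
\ldots, \beta_{i4} = x_i \beta_i'$.  Set
$$ \Phi_i(X) = u_{\beta_{i0}}(X) \cdots u_{\beta_{i4}}(X) \, x_i .$$
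The matrices $\Phi_i$ and $\Phi_i^{-1}$ are polynomials in $X$ of
degree at most five.  Their parts of degree five are
$$ T_i^+ = N_{\beta_{i0}}(X) \cdots N_{\beta_{i4}}(X) \, x_i, \qquad
T_i^- = - x_i^{-1} N_{\beta_{i4}}(X) \cdots N_{\beta_{i0}}(X) .$$
Let $\beta'' = (V'',W'')$ be one of the $2d+1$ chosen blocks.  If
$\beta'' \neq \beta_i'$ then $x_i \beta''$ is linked to $\beta_{i4}$,
and if $\beta'' \neq \beta_i$ then $\beta''$ is linked to
$\beta_{i0}$.  Five applications of \eqref{step} give, up to non-zero
constants,
$$ T_i^+ V'' = V_i X^5 \ \text{ if } \beta'' \neq \beta_i', \qquad
T_i^- V'' = V_i' X^5 \ \text{ if } \beta'' \neq \beta_i .$$
The part of degree $5\ell$ of $w(\Phi(X))$ is the product of the
$T_i^\pm$ prescribed by the letters of $w$.  Apply these to $V$ one at
a time, starting from the right.  The block $\beta_i'$ resp. $\beta_i$
appears only immediately after applying $T_i^-$ resp. $T_i^+$.  Since
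$w$ is reduced, the formulas above apply at every step.  The result is
a non-zero constant times $V_i X^{5\ell}$ or $V_i' X^{5\ell}$ for some
$i$.  Both $W V_i$ and $W V_i'$ are non-zero scalars.
\end{proof}

\begin{theorem} \label{fibers}
Let $G$ be a semisimple group of rank $r$ over an algebraically closed
field of any characteristic, and $w$ a non-trivial word of length
$\ell$.  For every $g \in G$,
$$ \codim w^{-1}(g) \ge \max \left( \frac{r}{2}, \frac{\dim G}{2880 \,
  \ell} \right) .$$
\end{theorem}

\begin{proof}
The first bound follows from Corollary \ref{rank}.  For the second, by
Lemma \ref{dims} \eqref{isog} and additivity under products we may
assume that $G$ is simple, and replace it by any isogenous group.  If
$\dim G \leq 248$, the second bound follows from the first.  Otherwise
$G$ is classical, and we may take it to be one of the groups of the
previous subsection, with $n \ge 12$.  (In characteristic two, type
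$B_r$ is isogenous to type $C_r$.)  Set $m = \lfloor n/12 \rfloor \ge
n/24$.

Let $Z$ be a component of $w^{-1}(g)$, choose $x \in Z$, and apply
Proposition \ref{power}.  On $\Phi^{-1}(Z)$ the entries of
$W(w(\Phi(X)) - g)V$ vanish.  By Lemma \ref{dims} \eqref{pull} and
\eqref{lead},
$$ \codim Z \ge \codim \Phi^{-1}(Z) \ge \codim \{ X \in \Mat_m \mid
X^{5\ell} = 0 \} .$$
The last set is a finite union of conjugacy classes.  The class of $X$
has codimension $\sum_{j=1}^{5\ell} m_j^2$, where the integers $m_j =
\dim \ker X^j - \dim \ker X^{j-1}$ have sum $m$.  Hence
$$ \codim Z \ge \frac{m^2}{5 \ell} \ge \frac{n^2}{2880 \, \ell} \ge
\frac{\dim G}{2880 \, \ell} . \qedhere $$
\end{proof}

By Example \ref{powers}, Theorem \ref{fibers} is sharp up to an
absolute constant for every $G$ and every $\ell$ invertible in $k$.

\section{Word measures on finite simple groups}

In this section we prove the bounds for finite simple groups.  Theorem
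\ref{fibers} handles the groups of Lie type whose rank is bounded in
terms of $\ell$.  For the others we follow the trajectories of vectors
or points under the letters of the word.  This method goes back to
Broder-Shamir \cite{bs}, and versions of the next two lemmas appear in
Larsen-Shalev \cite{ls:fibers}, Larsen-Shalev-Tiep \cite{lst} and
Eberhard-Jezernik \cite{ej}.  We give proofs in order to keep track of
the dependence on $\ell$.

\subsection{Classical groups of large rank}

Let $\F$ be a finite field with $q$ elements.  Let $H$ be $GL_n(\F)$
or the full isometry group of an alternating, Hermitian or quadratic
form on $\F^n$ whose associated pairing is non-degenerate.

\begin{lemma} \label{classical}
Let $n \ge 20$ and let $w$ be a non-trivial word of length $\ell$.
For uniformly random $x \in H^d$, the probability that $w(x)$ is a
scalar is at most
$$ (\ell q^{-n/5})^{\lfloor n/(10 \ell + 10) \rfloor} .$$
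\end{lemma}

\begin{proof}
Let $D$ be a subspace and $v \notin D$ a vector with $\dim (D + \F v)
\leq n/10$.  We first show that the orbit of $v$ under the pointwise
stabilizer of $D$ has at least $q^{3n/10}$ elements.  This is clear
for $GL_n(\F)$.  Otherwise there is a totally singular subspace of
dimension at least $n/2 - 1$.  Let $z$ range over its intersection
with $(D + \F v)^\perp$.  By Witt's theorem, every vector $v + z$ not
in $D$ lies in the orbit.  The number of these is at least $q^{2n/5 -
  1} - q^{n/10} \ge q^{3n/10}$.

Write $w(x) = y_\ell \cdots y_1$, where each $y_j$ is one of the
letters $x_i^{\pm 1}$.  We reveal $x$ in $\lfloor n/(10\ell + 10)
\rfloor$ rounds.  In each round, choose $v_0$ outside the span of all
vectors seen so far, and reveal $v_j = y_j v_{j-1}$ for $j = 1,2,
\ldots,\ell$.  Call step $j$ a {\em coincidence} if $v_j$ lies in the
span of all vectors seen before it, and end the round at the first
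coincidence.  At most $n/10$ vectors are seen in total.

At any stage each letter $x_i^{\pm 1}$ is known on a subspace, and
conditionally on what has been revealed it is uniform among the
elements of $H$ with the known restriction.  Suppose that the current
round reaches step $j$.  Since $w$ is reduced, the subspace on which
$y_j$ is known lies in the span of the vectors seen before $v_{j-1}$.
It therefore does not contain $v_{j-1}$.  By the first paragraph,
$v_j$ is uniform on a set with at least $q^{3n/10}$ elements, so step
$j$ is a coincidence with conditional probability at most $q^{-n/5}$.
Each round thus contains a coincidence with conditional probability at
most $\ell q^{-n/5}$.  If $w(x)$ is a scalar, then every round
contains one.
\end{proof}

\subsection{Alternating groups}

Denote by $\fix(g)$ the number of fixed points of a permutation $g$.

\begin{lemma} \label{alternating}
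Let $w$ be a non-trivial word of length $\ell$, let $n$ be
sufficiently large in terms of $\ell$, and let $f \ge n^{0.9}$.  For
uniformly random $x \in A_n^d$, the probability that $\fix(w(x)) \ge
f$ is at most $n^{-f/(2\ell)}$.
\end{lemma}

\begin{proof}
Assume $d \leq \ell$ and first take $x$ uniform in $S_n^d$.  Form the
graph on $\{ 1,\ldots,n \}$ with an edge $(a,i)$ from $a$ to $x_i(a)$
for each $a$ and $i$.  The trajectory of a fixed point of $w(x)$ is a
closed path of length $\ell$ without backtracking.  A shortest
non-trivial closed subpath is a cycle with no repeated edge, labelled
by a subword of $w$.  Choose one such cycle for each fixed point, and
let $B$ be a minimal set of edges meeting all the chosen cycles.

A trajectory is determined by its $j$-th edge for any given $j$, so
each edge lies on at most $\ell$ trajectories.  Hence $b = |B|$ is at
least $\fix(w(x))/\ell$.  By minimality, each $(a,i) \in B$ is the
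only edge of $B$ on some chosen cycle.  So $x_i(a)$ is reached from
$a$ along a path of edges outside $B$.  The label of this path is
determined by a subword of $w$ and a position in it, which leaves at
most $\ell^3$ possibilities.

Now fix a set $B$ of $b$ pairs $(a,i)$, of which $b_i$ have second
entry $i$, and fix the $b$ labels.  Given the values $x_i(a)$ for
$(a,i) \notin B$, the remaining values are uniform among $\prod b_i!
\ge b!/d^b$ possibilities.  At most one of these is compatible with
the labels.  The probability that $\fix(w(x)) \ge f$ is therefore at
most
$$ \sum_{b \ge f/\ell} \binom{dn}{b} \frac{\ell^{3b} d^b}{b!} \leq
\sum_{b \ge f/\ell} \left( \frac{e^2 \ell^5 n}{b^2} \right)^b \leq 2
n^{-0.7 f/\ell} $$
for large $n$, since $b \ge n^{0.9}/\ell$.  Conditioning on $x \in
A_n^d$ multiplies this bound by at most $2^\ell$, and the lemma
follows.
\end{proof}

\subsection{Fibers and Fourier coefficients}

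\begin{theorem} \label{finite}
There is an absolute constant $c > 0$ with the following property.
Let $w$ be a non-trivial word of length $\ell$ and $\Gamma$ a finite
simple group whose order is sufficiently large in terms of $\ell$.
Then
\begin{enumerate}
\item \label{fib} {\rm (Fibers)} $p_{w,\Gamma}(g) \leq
  |\Gamma|^{-1/(3000 \ell)}$ for all $g \in \Gamma$;
\item \label{four} {\rm (Fourier coefficients)} $|a_w(\chi)| \leq
  \chi(1)^{-c/\ell}$ for all irreducible characters $\chi$ of
  $\Gamma$.
\end{enumerate}
\end{theorem}

\begin{proof}
By the classification of finite simple groups we may assume that
$\Gamma$ is alternating or of Lie type.  We also assume $d \leq \ell$.

We begin with \eqref{fib}.  For $\Gamma = A_n$, Lemma
\ref{alternating} applied to $\ti{w}$ with $f = n$ gives, by
\eqref{square},
$$p_{w,\Gamma}(g)^2 \leq n^{-n/(4\ell)} \leq |\Gamma|^{-1/(4\ell)} .$$

Next let $\Gamma$ be classical of large dimension $n$.  Then $\Gamma$
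is the quotient, by its scalars, of a subgroup of index at most $4q$
in a group $H$ as in Lemma \ref{classical}.  Applying that lemma to
$\ti{w}$ gives
$$ p_{w,\Gamma}(g)^2 \leq (4q)^{2\ell} \, (2 \ell q^{-n/5})^{\lfloor
  n/(20 \ell + 10) \rfloor} \leq q^{-n^2/(200 \ell)} \leq
|\Gamma|^{-1/(200 \ell)} $$
for all $q$ and all $n \ge n_0(\ell)$.

The remaining groups belong to finitely many root systems, depending
on $\ell$.  Write $\Gamma = [G^\sigma,G^\sigma]$ with $G$ adjoint
simple and $\sigma$ a Steinberg endomorphism.  The index of $\Gamma$
in $G^\sigma$ and the degrees of the equations defining the fiber
$w^{-1}(g) \subset G^d$ are bounded in terms of $\ell$.  By Theorem
\ref{known} \eqref{lp} and Theorem \ref{fibers},
$$ p_{w,\Gamma}(g) \leq C(\ell) \, |\Gamma|^{-1/(2880 \ell)} .$$
This proves \eqref{fib}.

For \eqref{four} we may assume that $\chi \neq 1$, so that $\chi(1)
\ge m(\Gamma)$ is large in terms of $\ell$.  Suppose first that
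$\Gamma$ is of Lie type.  With $A$ as in Theorem \ref{known}
\eqref{classes}, set
$$ \epsilon = \frac{1}{3000 \ell}, \qquad \delta =
\frac{\epsilon}{2(A+1)}, \qquad \Sigma = \{ g \in \Gamma \mid
|g^\Gamma| \leq |\Gamma|^\delta \} .$$
Every non-trivial conjugacy class has more than $m(\Gamma)$ elements,
since $\Gamma$ permutes it non-trivially.  So either $\Sigma = \{ 1
\}$, or $m(\Gamma) \leq |\Gamma|^\delta$ and $|\Sigma| \leq k(\Gamma)
|\Gamma|^\delta \leq |\Gamma|^{\epsilon/2}$.  In both cases
\eqref{fib} shows that $\Sigma$ has measure at most
$|\Gamma|^{-\epsilon/2} \leq \chi(1)^{-\epsilon}$.  Using Theorem
\ref{known} \eqref{lt} on the complement of $\Sigma$, we obtain
$$ |a_w(\chi)| \leq \chi(1)^{-\epsilon} + \chi(1)^{-\gamma \delta} .$$
Both exponents are absolute multiples of $1/\ell$, and \eqref{four}
follows.

Now let $\Gamma = A_n$.  The measure $p_{w,A_n}$ is invariant under
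conjugation by $S_n$.  Hence $a_w(\chi)$ is the expected value of
$\psi(w(x))/\psi(1)$, where $\psi$ is an irreducible character of
$S_n$ whose restriction contains $\chi$.  Set
$$ f_1 = \frac{\log \psi(1)}{2 \log n} \leq \frac{n}{4}, \qquad f_0 =
\max(n^{0.9}, f_1) .$$
We claim that $|\psi(g)| \leq \psi(1)^{0.98}$ whenever $f = \fix(g)
\leq f_0$.  If $f \leq n^{0.9}$, this follows from Theorem \ref{known}
\eqref{ls}.  If $f \leq f_1$, regard $g$ as an element of $S_{n-f}$
without fixed points.  By Frobenius reciprocity, each irreducible
constituent $\psi'$ of the restriction of $\psi$ to $S_{n-f}$
satisfies $\psi'(1) \ge \psi(1)/n^f \ge \psi(1)^{1/2}$.  Theorem
\ref{known} \eqref{ls} for $S_{n-f}$ gives $|\psi'(g)| \leq \psi'(1)
\psi(1)^{-0.02}$, and summing over the constituents proves the claim.
By Lemma \ref{alternating},
$$ |a_w(\chi)| \leq \psi(1)^{-0.02} + n^{-f_0/(2\ell)} \leq
\psi(1)^{-0.02} + \psi(1)^{-1/(4\ell)} .$$
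Since $\psi(1) \ge \chi(1)$, this completes the proof.
\end{proof}

\subsection{Products of words}

\begin{theorem} \label{waring}
There is an absolute constant $C$ such that if $w_1,\ldots,w_t$ are
non-trivial words of lengths $\ell_1,\ldots,\ell_t$ with
$$ \frac{1}{\ell_1} + \cdots + \frac{1}{\ell_t} \ge C, $$
then $w = w_1 * \cdots * w_t$ is almost uniform in $L^\infty$ on
finite simple groups.  In particular, this holds for any $t \ge C
\ell$ non-trivial words of length at most $\ell$.
\end{theorem}

\begin{proof}
Take $C = 4/c$, with $c$ as in Theorem \ref{finite}.  For large
$\Gamma$ we have $|a_w(\chi)| = \prod_i |a_{w_i}(\chi)| \leq
\chi(1)^{-4}$.  The right-hand side of \eqref{inversion} then tends to
zero by Theorem \ref{known} \eqref{zeta}.
\end{proof}

\begin{corollary} \label{flat}
For $w$ as in Theorem \ref{waring}, the morphism $w: G^d \to G$ is
flat for every semisimple group $G$ over a field of any
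characteristic.
\end{corollary}

\begin{proof}
We follow \cite[Proposition 2.5]{lst}.  It suffices to show that all
geometric fibers have dimension at most $(d-1) \dim G$.  By Lemma
\ref{dims} \eqref{isog} we may assume that $G$ is simple and simply
connected, and we take its split form over $\Z$.  For large $q$, the
quotient of $G(\F_q)$ by its center is simple, and the center has
bounded order.  By Theorem \ref{waring}, every fiber of $w$ over a
point of $G(\F_q)$ has $O(q^{(d-1) \dim G})$ rational points.  The
Lang-Weil estimates give the dimension bound for all fibers over
points of $G(\ovl{\F}_p)$, for every prime $p$.  The locus in the
$\Z$-scheme $G^d$ where the fiber dimension is larger is closed and
has no closed points, so it is empty.
\end{proof}

\begin{remark} (Optimality)
By Example \ref{powers}, Theorem \ref{waring} fails for every $C < 1$.
It follows that the order $1/\ell$ of the exponent in Theorem
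\ref{finite} \eqref{four} cannot be improved, and the same example
shows this for Theorem \ref{finite} \eqref{fib}.  The convolution of
$t < \ell$ copies of $x^\ell$ has a fiber of codimension at most $t(r
+ \dim(G)/\ell)$ when $\ell$ is invertible in $k$, and so is not flat
on simple groups of large rank.  Thus the optimal power of $\ell$ in
the flatness question of \cite{gh} is one.  We have not determined the
best absolute constants, and the lower bound on $|\Gamma|$ in Theorem
\ref{finite} is not explicit.
\end{remark}

\end{document}
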